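\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\IC}{\on{IC}} \nc{\Gr}{\on{Gr}} \nc{\Hom}{\on{Hom}} \nc{\End}{\on{End}}
\nc{\Ext}{\on{Ext}} \nc{\Rep}{\on{Rep}} \nc{\Sph}{\on{Sph}} \nc{\Ind}{\on{Ind}}
\nc{\Hecke}{\on{Hecke}} \nc{\Conv}{\on{Conv}} \nc{\CT}{\on{CT}} \nc{\ev}{\on{ev}}
\nc{\Fls}{\on{Fl}^{\frac{\infty}{2}}} \nc{\ICs}{\on{IC}^{\frac{\infty}{2}}}
\nc{\BunNb}{\overline{\on{Bun}}_N} \nc{\pH}{{}^p\!H} \nc{\ol}{\overline}
\nc{\cG}{{\check G}} \nc{\cT}{{\check T}} \nc{\cB}{{\check B}}
\nc{\CA}{\mathcal A} \nc{\CB}{\mathcal B} \nc{\CG}{\mathcal G} \nc{\CH}{\mathcal H}
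\nc{\CK}{\mathcal K} \nc{\CO}{\mathcal O} \nc{\CP}{\mathcal P} \nc{\CR}{\mathcal R}
\nc{\CV}{\mathcal V} \nc{\CY}{\mathcal Y} \nc{\CZ}{\mathcal Z}
\nc{\oCZ}{\overset{\circ}{\CZ}{}}
\nc{\fp}{\mathfrak p} \nc{\fq}{\mathfrak q} \nc{\fs}{\mathfrak s} \nc{\fF}{\mathfrak F}
\nc{\BD}{\mathbb D} \nc{\sfe}{\mathsf e} \nc{\bG}{\mathbf G} \nc{\bT}{\mathbf T}

\begin{document}

\title[Perverse sheaves on the semi-infinite flag manifold]{Perverse sheaves on the semi-infinite flag manifold:\\
every level and every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper continues the study of the semi-infinite intersection cohomology sheaf of \cite{Ga1,Ga2}, and determines the
category to which it belongs. We prove that perverse sheaves of finite length on the semi-infinite flag manifold, defined via
Drinfeld's compactification, are equivalent to finitely generated graded Hecke eigensheaves on the affine Grassmannian.
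This holds for every level structure and for coefficients of every characteristic. It settles conjectures of
Arkhipov--Bezrukavnikov--Braverman--Gaitsgory--Mirkovi\'c and of Zabeth.

\medskip

Consequently, this category depends only on the formal disc and carries an action of the Weyl group. In combination
with a theorem of Bezrukavnikov and Riche, we realize the principal block of graded representations of the Frobenius kernel
by perverse sheaves on the semi-infinite flag manifold.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is the problem?}

\sssec{}

Let $G$ be a connected reductive group, and set $O=k[\![t]\!]$, $K=k(\!(t)\!)$. Since the work of Feigin--Frenkel \cite{FF},
Lusztig \cite{Lu} and Finkelberg--Mirkovi\'c \cite{FM}, one expects the semi-infinite flag manifold
$$\Fls=N(K)T(O)\backslash G(K)$$
to carry a category of perverse sheaves. Its Iwahori-monodromic part should be the principal block of the graded small quantum group
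when the coefficients have characteristic $0$, and of the graded Frobenius kernel when they have characteristic $\ell$.
The difficulty is that the orbits in $\Fls$ have infinite dimension and infinite codimension.

\sssec{}

In \cite{Ga1,Ga2}, Gaitsgory constructed the basic object $\ICs$ of this theory. The construction of \cite{Ga1} uses only
the formal disc, but it is not a middle extension. The construction of \cite{Ga2} is a middle extension, but it uses the Ran space of a curve.
Both are pullbacks of the IC sheaf of Drinfeld's compactification $\BunNb$. A description of $\ICs$ that is at once local and of
intersection cohomology type is left open in \cite[Sect. 0.1]{Ga2}.

\sssec{}

The same tension exists for the category as a whole. For each level $H\subset G(O)$ there are two candidates.

\begin{itemize}
\item The \emph{global} category $\CB_H$ consists of actual perverse sheaves on a version of $\BunNb$ with poles and level
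structure at a point. Its irreducible objects are middle extensions. Its definition involves a complete curve.

\item The \emph{local} category $\Hecke_H$ consists of $H$-equivariant graded Hecke eigensheaves on the affine Grassmannian.
It is the category that local geometric Langlands attaches to the trivial local system, with a grading by the dual torus.
Its definition does not mention $\Fls$.
\end{itemize}

Convolution with the IC sheaf of $\BunNb$ gives a functor $\Conv$ from the second to the first.

\sssec{}

This functor was introduced in \cite{ABBGM}. It is proved there to be an equivalence on objects of finite length when $H$ is the
pro-unipotent radical $I^0$ of the Iwahori subgroup and the coefficients have characteristic $0$. The proof uses the highest weight structure, which is special to
that level.

For deeper levels, exactness and full faithfulness are \cite[Conjecture 6.1.5]{ABBGM}. The authors also ask for the essential image,
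and explain that they cannot conjecture a precise answer because the finiteness properties of the two sides are not understood.

For coefficients of positive characteristic and $H=I^0$, Achar and Riche \cite{AR} studied the local category. Zabeth \cite{Za} constructed the functor
and conjectured that it is an equivalence.

\ssec{What is proved here?}

\sssec{}

Our main result, Theorem \ref{t:main}, says that for \emph{every} level $H$ and coefficients of \emph{any} characteristic, the functor
$$\Conv:\Hecke_H\to \Ind(\CB_H)$$
is an equivalence of abelian categories. Finitely generated Hecke objects correspond to perverse sheaves of finite length.
This proves both conjectures and answers the question about the image.

\sssec{}

Three consequences are derived in Sect. \ref{ss:appl}.

First, $\CB_H$ depends only on the formal disc. Thus $\ICs$ comes from a middle extension in a category that is purely local.
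(This is not the category of $N(K)$-equivariant sheaves on the affine Grassmannian, where $\ICs$ is not a middle extension.)

Second, the Weyl group acts on $\CB_H$ by exact functors. This is a categorical counterpart, at every level,
of the Weyl group action on the Schwartz space of \cite{BK}.

Third, for coefficients of characteristic $\ell$ larger than the Coxeter number, the category $\CB_{I^0}$ is the extended principal block of
$\bG_1\bT$-modules. Here we use the main application of \cite{BeR}, which excludes $\ell=19$ in type $E_7$ and $\ell=31$ in type $E_8$.

\sssec{}

The proof does not use highest weight categories or the Decomposition Theorem. It has two new steps.

The first is that $\Hom$ and $\Ext^1$ between convolutions at \emph{any} level are controlled by $\Hom$, $\Ext^1$ and $\Ext^2$ at the
\emph{spherical} level. All that is needed about $\Ext^2$ is the injectivity of one map. We deduce it from Gaitsgory's
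description of $\ICs$ as a limit of translated spherical sheaves.

The second is that the convolution of an irreducible object is semi-simple. We show that all its irreducible sub-objects and quotients are built from
one and the same perverse sheaf on $G(O)/H$. We then use the action of the dual group on its endomorphisms.

\sssec{}

Several ingredients are not new, and we include proofs because we need them in the present generality.
The exactness of convolution and the Hecke property go back to \cite{FM,BG,ABBGM}, and to \cite{Za} for modular coefficients.
Proposition \ref{p:stalks} is a finite form of the local-to-global comparison of \cite{Ga1} and \cite[Sects. 2.7 and 3.3]{Ga2}; see
\cite{ADR} for modular coefficients in good characteristic. The relation between the estimates of Sect. \ref{s:Zast}
and the motion of the point along the curve is taken from \cite[Sect. 2.9]{Ga2}.
The passage from a group to its Frobenius kernel via Hecke objects is from \cite{AG,AR}.

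\ssec{Organization}

\sssec{}

In Sect. \ref{s:cat} we define the two categories and state the theorem. In Sect. \ref{s:Zast} we prove two estimates on Zastava spaces.
In Sect. \ref{s:conv} we restrict convolutions to strata and establish the Hecke property.

\sssec{}

Sects. \ref{s:Ext} and \ref{s:ss} contain the two steps described above. In Sect. \ref{s:proof} we finish the proof and give the applications.

\ssec{Conventions and notation}

\sssec{}

The ground field $k$ is algebraically closed. We work with one of the following sheaf theories, with field of coefficients $\sfe$:

\smallskip

\noindent(i) constructible \'etale sheaves, with $\sfe=\ol{\mathbb F}_\ell$ or $\ol{\mathbb Q}_\ell$ and $\ell$ invertible in $k$;

\noindent(ii) $k=\mathbb C$ and constructible sheaves in the classical topology, with any algebraically closed $\sfe$;

\noindent(iii) $k=\sfe=\mathbb C$ and holonomic D-modules, as in \cite{ABBGM}.

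\smallskip

We write $D(-)$ for the bounded derived category, $\BD$ for Verdier duality and $\pH^i$ for perverse cohomology. We distinguish
\emph{perverse} degrees from \emph{ordinary} ones. In case (iii), ordinary degrees are used only for complexes with regular singularities.

\sssec{}

We fix opposite Borel subgroups $B=TN$ and $B^-=TN^-$ of $G$. Let $\Lambda$ be the coweight lattice, and let $\Lambda^{\on{pos}}$ be the monoid
spanned by the positive coroots. We write $\mu\leq\lambda$ if $\lambda-\mu\in\Lambda^{\on{pos}}$, and we set
$$|\lambda|:=\langle\lambda,2\check\rho\rangle.$$
A coweight is \emph{deep} if its pairings with all simple roots are sufficiently large.

We let $\cG\supset\cT$ be the dual group and dual torus over $\sfe$. The symbol $\Rep$ refers to finite-dimensional representations.

\sssec{}

We fix a smooth connected complete curve $X$ and a point $x\in X$ with completed local ring $O$. Set $G_n:=G(O/t^n)$, and similarly $B_n$, $T_n$.

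A \emph{level} is a subgroup $H\subset G(O)$ that is the preimage of a smooth connected subgroup of $G_n$, for some $n\geq 1$.
Examples are $G(O)$, $I^0$ and the congruence subgroups.

\section{The local and the global category} \label{s:cat}

In this section we introduce the objects that appear in the main theorem.

\ssec{Sheaves on the affine Grassmannian}

\sssec{}

Let $D_H$ be the derived category of left $G(O)$-equivariant complexes on $G(K)/H$ with finite-dimensional support, and let $\CA_H$ be its perverse heart.
Inversion identifies $\CA_H$ with the category of $H$-equivariant perverse sheaves on $\Gr:=G(K)/G(O)$.

The monoidal category $\Sph:=D_{G(O)}$ acts on $D_H$ by left convolution $\star$.

\sssec{} \label{sss:MV}

Let $\Gr^\nu$, $S^\eta$, $S^{-,\eta}$ be the orbits of $G(O)$, $N(K)$, $N^-(K)$ on $\Gr$; here $\nu$ is dominant.
We use the following results of \cite{MV} (see also \cite{BaR}).

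\smallskip

\noindent(a) When non-empty, $S^\eta\cap\Gr^\nu$ has dimension $\frac12|\nu+\eta|$, and $S^{\eta}\cap S^{-,\zeta}$ has dimension $\frac12|\eta-\zeta|$.
The intersections $\ol{S}{}^{-\nu}\cap\ol{\Gr}{}^{-w_0\nu}$ and $S^\zeta\cap S^{-,\zeta}$ are single points.

\smallskip

\noindent(b) For $V\in\CA_{G(O)}$, the cohomology $H^\bullet_c(S^\eta,V)$ is concentrated in degree $|\eta|$, and $H^\bullet_c(S^{-,\eta},V)$ in degree $-|\eta|$.

\smallskip

\noindent(c) There is a monoidal equivalence $\Rep(\cG)\simeq\CA_{G(O)}$, which we omit from the notation. We normalize it so that the weight spaces are
$$V(\eta)=H_c^{-|\eta|}(S^{-\eta},\on{inv}^*V),$$
where $\on{inv}$ is inversion on $G(K)$. The tensor structure on $V\mapsto\oplus_\eta V(\eta)$ is given by fusion.

\smallskip

\noindent(d) The Weyl module $\Delta^\nu$ and the dual Weyl module $\nabla^\nu$ are the $\pH^0$ of the $!$- and $*$-extensions of the constant perverse sheaf on $\Gr^\nu$.

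\sssec{} \label{sss:Weyl gap}

The triangle ${}^p\tau^{\leq-1}j_!\to j_!\to\pH^0j_!$ shows that the $*$-restriction of $\Delta^\nu$ to each smaller orbit lies in perverse degrees $\leq-2$.
Dually, the $!$-restriction of $\nabla^\nu$ lies in perverse degrees $\geq2$.

\ssec{The graded Hecke category}

\sssec{}

Consider the algebra $\CO(\cG)$ in $\Ind(\Rep(\cG))$. It carries a second, commuting, action of $\cG$. Restricting that action to $\cT$ gives a grading
$$\CO(\cG)=\underset{\lambda\in\Lambda}\oplus\,\CR_\lambda,\qquad\CR_\lambda:=\on{Ind}_\cT^\cG(\sfe^\lambda),\qquad\CR:=\CR_0=\CO(\cG/\cT).$$

We define $\Hecke_H$ to be the category of $\CR$-modules in $\Ind(\CA_H)$. (Convolution with $V\in\Rep(\cG)$ is t-exact on $D_H$. This is well known, and is
reproved in Corollary \ref{c:exact}.) A module is \emph{finitely generated} if it is a quotient of $\CR\star F$ with $F\in\CA_H$.

\begin{rem}
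In \cite{ABBGM,AR}, graded Hecke objects are defined as $\Lambda$-graded $\CO(\cG)$-modules. Since
$\CR_\lambda\otimes_\CR\CR_\mu\simeq\CR_{\lambda+\mu}$, taking the component of degree $0$ is an equivalence from that category to ours.
\end{rem}

\ssec{Drinfeld's compactification with poles}

\sssec{}

Consider the ind-stack that classifies a $G$-bundle $\CP$ on $X$ together with non-zero maps
$$\kappa^{\check\lambda}:\CO_X\to\CV^{\check\lambda}_\CP(\infty\cdot x)$$
satisfying the Pl\"ucker relations, see \cite{BG}. The torus $T$ acts by scaling $\kappa$, and we let $\CY$ be the quotient stack.
It is the union of the closed substacks $\CY^{\leq\lambda}$, on which $\kappa^{\check\lambda}$ has a pole of order at most $\langle\lambda,\check\lambda\rangle$.
Each $\CY^{\leq\lambda}$ is the quotient by $T$ of the version of $\BunNb$ twisted by the $T$-bundle $\CO(-\lambda\cdot x)$.

If $[G,G]$ is not simply connected, we make the usual correction to the definition of $\BunNb$, see \cite[Sect. 7]{Sch}.
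The facts recalled here and in Sect. \ref{ss:Zast} then hold as stated.

\sssec{}

For $\mu\in\Lambda$ and $\gamma\in\Lambda^{\on{pos}}$, let $\CY^{\mu,\gamma}$ be the locally closed substack where the pole at $x$ has order exactly $\mu$ and the divisor of zeroes
of $\kappa$ on $X-x$ has degree $\gamma$. We call these the \emph{strata}. A finite union of the $\CY^{\leq\lambda}$ can be exhausted by open substacks, each obtained from
the previous one by adding a single closed stratum.

A point of $\CY^{\mu,\gamma}\subset\CY^{\leq\lambda}$ has a \emph{defect divisor}: the sum of $(\lambda-\mu)\cdot x$ and the divisor of zeroes on $X-x$.

Write $\CY^\mu:=\CY^{\mu,0}$. This is the quotient by $T$ of a twisted $\on{Bun}_N$. It is smooth, connected, and has the cohomology of $\on{pt}/T$. Its dimension is
$$d_\mu=d_0+|\mu|.$$
Let $\IC_\mu\in D(\CY)$ be the middle extension of the constant perverse sheaf on $\CY^\mu$.

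\sssec{}

Let $\CY_H\to\CY$ classify in addition a reduction to $H$ of the $G(O)$-torsor given by $\CP$ on the formal disc at $x$. We stratify it by the preimages
$\CY_H^{\mu,\gamma}$ of the strata, and we denote the embedding of $\CY^\mu_H$ by $\mathbf i_\mu$.

On $\CY^\mu$ the datum $\kappa$ defines a reduction of $\CP$ to $B$. Restriction to the disc gives a smooth map with connected fibers
$$\ev:\CY^\mu_H\to B_n\backslash G(O)/H.$$
Hence $\CG\mapsto\ev^*\CG[d_\mu]$ is an exact fully faithful functor from $B(O)$-equivariant perverse sheaves on $G(O)/H$ to perverse sheaves on $\CY^\mu_H$,
and it preserves irreducibility. For irreducible $\CG$ set
$$\IC_\mu(\CG):=(\mathbf i_\mu)_{!*}(\ev^*\CG[d_\mu]).$$

\sssec{}

We define $\CB_H$ to be the full subcategory of perverse sheaves on $\CY_H$ that have finite length and whose irreducible subquotients are of the form $\IC_\mu(\CG)$.

\begin{rem}
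In \cite[Sect. 4.2]{ABBGM} and \cite{Za}, perverse sheaves on $\Fls$ are singled out among perverse sheaves on $\CY_H$ by equivariance and factorization conditions.
The resulting category has the $\IC_\mu(\CG)$ as its irreducible objects and receives the functor $\Conv$.
By Theorem \ref{t:main}, its objects of finite length therefore form exactly $\CB_H$. We will not use those conditions.
\end{rem}

\ssec{Statement of the main theorem}

\sssec{}

Let $\CH$ classify a point $(\CP',\kappa)$ of $\CY$, a $G$-bundle $\CP$ with an $H$-structure at $x$, and an isomorphism $\CP'\simeq\CP$ over $X-x$. We have the maps
$$p:\CH\to\CY,\qquad q:\CH\to\CY_H,\qquad r:\CH\to G(O)\backslash G(K)/H.$$
The map $p$ is a locally trivial fibration with fiber $G(K)/H$, and $q$ is ind-proper. For $E\in D(\CY)$ and $F\in D_H$ set
$$E\star F:=q_!(p^*E\otimes r^*F)\in D(\CY_H).$$
This operation commutes with Verdier duality, and $(E\star U)\star F\simeq E\star(U\star F)$ for $U\in\Sph$. Write
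$$\Phi(F):=\IC_0\star F.$$

\sssec{}

In Theorem \ref{t:Hecke} we will identify $\CB_{G(O)}$ with $\Rep(\cT)$ as a module category over $\Rep(\cG)$. Evaluation at the base point
is a $\cT$-equivariant algebra homomorphism $\CR\to\sfe$. It therefore defines a right action
$$\epsilon:\IC_0\star\CR\to\IC_0.$$
For $M\in\Hecke_H$, let $\Conv(M)$ be the coequalizer of the two maps $\IC_0\star\CR\star M\rightrightarrows\IC_0\star M$.

\begin{thm} \label{t:main}
Let $H$ be any level.

\smallskip

\noindent{\em(a)} The functor $\Phi$ is t-exact, and it sends irreducible objects of $\CA_H$ to semi-simple objects of $\CB_H$.

\smallskip

\noindent{\em(b)} The functor $\Conv:\Hecke_H\to\Ind(\CB_H)$ is an equivalence. It identifies the finitely generated objects with $\CB_H$.
\end{thm}

\section{Two estimates obtained by moving the point} \label{s:Zast}

In this section we collect the information on the singularities of $\BunNb$ that we need. We will not need to compute the stalks of its IC sheaf.

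\ssec{Recollections on Zastava spaces} \label{ss:Zast}

\sssec{}

Fix $\lambda$. For $\gamma\in\Lambda^{\on{pos}}$, let $X^\gamma$ be the space of $\Lambda^{\on{pos}}$-valued divisors of degree $\gamma$.
The Zastava space $\CZ^\gamma$ classifies a point of the twisted $\BunNb$ together with a generically transversal reduction to $B^-$, whose divisor
of non-transversality has degree $\gamma$. We have the maps
$$\fq:\CZ^\gamma\to\CY^{\leq\lambda},\qquad\fp:\CZ^\gamma\to X^\gamma,\qquad\fs:X^\gamma\to\CZ^\gamma,$$
where $\fs$ is a section of $\fp$. The open subscheme $\oCZ^\gamma:=\fq^{-1}(\CY^\lambda)$ is smooth and dense, of dimension $|\gamma|$.

\sssec{}

The following geometric facts can be found in \cite{FM,BFGM}.

\smallskip

\noindent(Z1) Over the locus of disjoint divisors, $\CZ^{\gamma_1}\times\CZ^{\gamma_2}$ is identified with the pullback of $\CZ^{\gamma_1+\gamma_2}$, compatibly with $\fs$.
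Near $\gamma\cdot y$, an \'etale coordinate at $y\in X$ identifies $(\CZ^\gamma,\fp,\fs)$ with the pullback of its analog for $\mathbb A^1$.

\smallskip

\noindent(Z2) The map $\fp$ is affine, and an action of $\mathbb G_m$ contracts $\CZ^\gamma$ along its fibers onto $\fs(X^\gamma)$. The defect divisor of $z$ is at most $\fp(z)$,
with equality exactly on $\fs(X^\gamma)$.

\smallskip

\noindent(Z3) The fiber of $\fp$ over $\gamma\cdot x$ is $\ol S{}^\lambda\cap S^{-,\lambda-\gamma}$.

\smallskip

\noindent(Z4) The map $\fq$ is smooth if $\gamma$ is deep. A point of $\CY^{\leq\lambda}$ with defect divisor $D$ is the image of a point
$(\fs(D),z')$ at which $\fq$ is smooth. Here $z'\in\oCZ^{\gamma'}$ for some $\gamma'$, and $\fp(z')$ is disjoint from $D$ and from $x$.

\ssec{The gap}

\sssec{}

The definition of a middle extension gives a gap of one degree on each boundary stratum. The freedom to move the defect gives a second one.

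\begin{prop} \label{p:gap} \hfill

\smallskip

\noindent{\em(a)} At a point of $\CY^{\leq\lambda}$ whose defect divisor has degree $\gamma\neq0$, the stalk of $\IC_\lambda$ lies in ordinary degrees $\leq-d_{\lambda-\gamma}-2$.

\smallskip

\noindent{\em(b)} For $\mu<\lambda$, the complex $\mathbf i_\mu^*\IC_\lambda$ has lisse cohomology and lies in perverse degrees $\leq-2$. The complex
$\mathbf i_\mu^!\IC_\lambda$ lies in perverse degrees $\geq2$.
\end{prop}

\begin{proof}
For $\gamma\neq0$, restrict $\IC_{\CZ^\gamma}$ to the curve $\{\fs(\gamma\cdot y),\,y\in X\}$. The result lies in perverse degrees $\leq-1$.
It has lisse cohomology, by (Z1) and translation invariance on $\mathbb A^1$. So it lies in ordinary degrees $\leq-2$.

Let the defect divisor be $\Sigma\,\gamma_j\cdot y_j$. In the chart (Z4), the complex $\IC_\lambda[-d_\lambda]$ becomes the external product of the
$\IC_{\CZ^{\gamma_j}}[-|\gamma_j|]$ and the constant sheaf on $\oCZ^{\gamma'}$. This gives (a).

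By (Z2), the preimage of $\CY^\mu$ in such a chart is open in $\{\fs((\lambda-\mu)\cdot x)\}\times\oCZ^{\gamma'}$. This gives lisseness.
The rest of (b) follows from (a) and duality.
\end{proof}

\begin{cor} \label{c:Ext1}
We have $\Ext^1(\IC_\lambda,\IC_\mu)=0$ for all $\lambda,\mu$. Hence $\CB_{G(O)}$ is semi-simple.
\end{cor}

\begin{proof}
Filter $\on{RHom}(\IC_\lambda,\IC_\mu)$ by the strata. A stratum $\CY^{\zeta,\gamma}$ with $\gamma\neq0$ contributes in degrees $\geq2$, by the definition of middle extension.
By Proposition \ref{p:gap}(b), so does $\CY^\zeta$, unless $\zeta=\lambda=\mu$. In that case the contribution to $\Ext^1$ is $H^1(\CY^\lambda,\sfe)=0$.
\end{proof}

\ssec{The central fiber}

\begin{prop} \label{p:fiber}
We have $H^i_c(\fp^{-1}(\gamma\cdot x),\IC_{\CZ^\gamma})=0$ for $i<0$.
\end{prop}

\begin{proof}
By (Z2) and the contraction principle (see \cite{Br}), we have $\fp_!\IC_{\CZ^\gamma}\simeq\fs^!\IC_{\CZ^\gamma}$. So we must show that the latter complex lies in ordinary degrees $\geq0$.
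Since $*$-direct image is left exact, it suffices to check this for its $!$-restrictions to the diagonal strata of $X^\gamma$.

By (Z1), we reduce to the main diagonal, with $\gamma\neq0$. There we have a complex on a curve in perverse degrees $\geq1$, and hence in ordinary degrees $\geq0$.
\end{proof}

\section{Convolution and the Hecke property} \label{s:conv}

In this section we show that the top cohomology of $\IC_\lambda\star F$ along each stratum is given by a local formula.

\ssec{Restriction to strata}

\sssec{}

For $F\in\CA_H$ and dominant $\nu$, let $F_\nu$ be the pullback of $F[-|\nu|]$ along
$$G(O)/H\to G(K)/H,\qquad u\mapsto t^\nu u.$$
Zariski-locally over $\Gr^\nu$, the restriction of $F$ is the external product of $F_\nu$ and the constant perverse sheaf on $\Gr^\nu$.
In particular, $F_\nu$ lies in perverse degrees $\leq0$. It is equivariant for the connected group $G(O)\cap t^{-\nu}G(O)t^\nu$, which contains $B(O)$.

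\sssec{}

For $\eta\in\Lambda$, consider the maps
$$G(O)/H\overset{\on{pr}}\longleftarrow S^{-\eta}\times G(O)/H\overset{a}\longrightarrow G(O)\backslash G(K)/H,\qquad a(s,u)=s^{-1}u,$$
and set
$$\CT_\eta(F):=\pH^0(\on{pr}_!a^*F[-|\eta|]).$$
This is a $B(O)$-equivariant perverse sheaf on $G(O)/H$. It vanishes for all but finitely many $\eta$. For $H=G(O)$ we have $\CT_\eta(V)=V(\eta)$.

\begin{prop} \label{p:strata}
Let $F\in\CA_H$ and $\lambda\in\Lambda$.

\smallskip

\noindent{\em(a)} The complex $\IC_\lambda\star F$ is perverse.

\smallskip

\noindent{\em(b)} For $\gamma\neq0$, its $*$-restriction to $\CY_H^{\mu,\gamma}$ lies in perverse degrees $\leq-1$.

\smallskip

\noindent{\em(c)} There is a canonical isomorphism $\pH^0\mathbf i_\mu^*(\IC_\lambda\star F)\simeq\ev^*\CT_{\mu-\lambda}(F)[d_\mu]$.
\end{prop}

\begin{proof}
Partition $q^{-1}(\CY_H^{\mu,\gamma})$ by the conditions that $p$ lands in $\CY^{\lambda',\gamma}$ and $r$ lands in $G(O)t^\nu G(O)$.
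Finitely many pieces meet the support of $r^*F$. Fix one, and set $\eta=\mu-\lambda'$ and $m=\frac12|\nu-\eta|$.
We describe this piece in two ways, by trivializing the $B$-bundle of $\CP'$, or of $\CP$, on the disc.

\smallskip

Locally on $\CY^{\lambda',\gamma}$, the piece is the product of $\CY^{\lambda',\gamma}$ and the preimage in $G(K)/H$ of $S^\eta\cap\Gr^\nu$.
The latter intersection has codimension $m$ in $\Gr^\nu$. So the restriction of $F$ to this preimage lies in perverse degrees $\leq-m$.

On the other hand, the fibers of $q$ on this piece are isomorphic to $S^{-\eta}\cap\Gr^{-w_0\nu}$, which has dimension $m$.
So $q_!$ raises perverse degrees by at most $m$.

\smallskip

Thus, if $\IC_\lambda|_{\CY^{\lambda',\gamma}}$ lies in perverse degrees $\leq-c$, then so does the contribution of our piece. We can always take $c=0$, and we can take $c=1$ if $\gamma\neq0$.
This proves (b) and, together with duality, (a).

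If $\gamma=0$ and $\lambda'\neq\lambda$, we can take $c=2$ by Proposition \ref{p:gap}(b). Therefore $\pH^0$ is computed by the open locus $\lambda'=\lambda$, on which $\IC_\lambda=\sfe[d_\lambda]$.
Up to nilpotents, that locus is the base change along $\ev$ of the map $\on{pr}$ modulo $B(O)$, and $r$ is given on it by $a$.
Since $d_\lambda=d_\mu-|\mu-\lambda|$, we obtain (c).
\end{proof}

\ssec{The spherical case}

\begin{prop} \label{p:split}
For $V\in\Rep(\cG)$ we have $\IC_\lambda\star V\simeq\underset{\eta}\oplus\,V(\eta)\otimes\IC_{\lambda+\eta}$.
\end{prop}

\begin{proof}
Set $E=\IC_\lambda\star V$. Suppose the assertion holds over an open union of strata. Add one closed stratum $i$, and let $j$ be the complementary open embedding.

If the stratum is $\CY^{\mu,\gamma}$ with $\gamma\neq0$, then $E$ has no quotient or sub-object supported on it, by Proposition \ref{p:strata}(b) and duality. So $E=j_{!*}j^*E$.

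If the stratum is $\CY^\mu$, then Proposition \ref{p:gap}(b) gives $\pH^0j_!j^*E\simeq j_{!*}j^*E\simeq\pH^0j_*j^*E$. The adjunction maps then exhibit $j_{!*}j^*E$ as a direct summand of $E$.
The complement is $i_*\pH^0i^*E$, which is constant with fiber $V(\mu-\lambda)$ by Proposition \ref{p:strata}(c).

Only finitely many strata contribute a non-zero complement, so the assertion holds on all of $\CY$.
\end{proof}

\sssec{}

For $E\in\CB_{G(O)}$, let $\Gamma_\mu(E)$ be the fiber of the constant perverse sheaf $\pH^0\mathbf i_\mu^*E$. By Corollary \ref{c:Ext1}, the functor
$$\Gamma=\oplus_\mu\Gamma_\mu:\CB_{G(O)}\to\Rep(\cT)$$
is an equivalence, and it sends $\IC_\lambda$ to $\sfe^\lambda$. Proposition \ref{p:strata}(c), extended additively from the objects $\IC_\lambda$, gives natural isomorphisms
$$\alpha_{E,V}:\Gamma(E\star V)\simeq\Gamma(E)\otimes V.$$

\begin{thm} \label{t:Hecke}
The isomorphisms $\alpha_{E,V}$ make $\Gamma$ an equivalence of right $\Rep(\cG)$-module categories.
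\end{thm}

\ssec{Proof of Theorem \ref{t:Hecke}}

We must check compatibility with $(\IC_\lambda\star V)\star W\simeq\IC_\lambda\star(V\otimes W)$. Following \cite{BG}, we let $W$ act at a moving point $y\in X$.

\sssec{} \label{sss:fusion}

Let us spell out the tensor structure in Sect. \ref{sss:MV}(c). Let $V\circledast W$ be the fusion product on the Beilinson--Drinfeld Grassmannian over $\{x\}\times X$.
For $\eta_1,\eta_2\in\Lambda$, consider the family of semi-infinite orbits whose fiber is $S^{-\eta_1-\eta_2}$ at $y=x$ and $S^{-\eta_1}\times S^{-\eta_2}$ at $y\neq x$.

Integrating $\on{inv}^*(V\circledast W)$ along this family gives a sheaf on $X$. Its stalk is $(V\otimes W)(\eta_1+\eta_2)$ at $x$, and $V(\eta_1)\otimes W(\eta_2)$ elsewhere.
The cospecialization map from the stalk at $x$ to the nearby stalk is the $(\eta_1,\eta_2)$-component of the tensor structure; see \cite[Sect. 6]{MV}.

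\sssec{}

Fix $\zeta,\eta\in\Lambda$ and set $\mu=\zeta+\eta$. Let $\CP_y$ be the $G$-bundle induced from the $T$-bundle $\CO(-\zeta\cdot x-\eta\cdot y)$, with its tautological meromorphic datum $\kappa$.
Consider the family over $X$ of modifications $\CP'$ of $\CP_y$ at $y$ such that $(\CP',\kappa)\in\CY$.
For $E\in\CB_{G(O)}$, integrate $p^*E\otimes r^*W$ along this family. Let $\CK(E)$ be the cohomology sheaf of the result in ordinary degree $-d_\mu$.

By base change, $\CK(E)_x=\Gamma_\mu(E\star W)$.

For $y\neq x$, the fiber of the family is $\ol S{}^{-\eta}$. By Proposition \ref{p:gap}(a) and Sect. \ref{sss:MV}(a), the orbit $S^{-\eta-\gamma}$ with $\gamma\neq0$ contributes in degrees
$$\leq-d_{\zeta-\gamma}-2-|\eta+\gamma|=-d_\mu-2.$$
The open orbit maps to $\CY^\zeta$. We conclude that $\CK(E)_y=\Gamma_\zeta(E)\otimes W(\eta)$.

\sssec{}

Cospecialization thus gives a map, natural in $E$,
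\begin{equation} \label{e:sp}
\Gamma_\mu(E\star W)\to\Gamma_\zeta(E)\otimes W(\eta).
\end{equation}
It is the $(\zeta,\eta)$-component of $\alpha_{E,W}$. Indeed, it suffices to check this for $E=\IC_\zeta$, since the target vanishes for the other irreducible objects.
In that case $\CK(E)$ is computed by the open locus $\CP'\in\CY^\zeta$, which is the family of the orbits $S^{-\eta}$ at $y$. So $\CK(E)$ is constant with fiber $W(\eta)$.

\sssec{}

Now take $E=\IC_\lambda\star V$. By base change, $\CK(E)$ is obtained by integrating $p^*\IC_\lambda\otimes r^*(V\circledast W)$ over modifications $\CP''$ of $\CP_y$ at $x$ and $y$.
The open locus $\CP''\in\CY^\lambda$ is the family of Sect. \ref{sss:fusion} with $(\eta_1,\eta_2)=(\zeta-\lambda,\eta)$.

We obtain a map from the sheaf of Sect. \ref{sss:fusion} to $\CK(E)$. By the construction of $\alpha$, this map is $\alpha^{-1}_{\IC_\lambda,V\otimes W}$ at $x$, and
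$\alpha^{-1}_{\IC_\lambda,V}\otimes\on{id}$ at $y\neq x$. A map of sheaves commutes with cospecialization. In view of the description of \eqref{e:sp}, this is the required compatibility.
\qed

\ssec{The leading term of an irreducible object}

\sssec{} \label{sss:leading}

Let $F\in\CA_H$ be irreducible, and let $G(O)t^\nu G(O)$ be the double coset that contains the generic point of its support. Then
$$\CG_F:=F_\nu$$
is an irreducible $B(O)$-equivariant perverse sheaf on $G(O)/H$. For $\nu'\neq\nu$, the complex $F_{\nu'}$ lies in perverse degrees $\leq-1$.
By Sect. \ref{sss:MV}(a), we have $\CT_\nu(F)=\CG_F$.

Every irreducible $B(O)$-equivariant $\CG$ is of the form $\CG_F$. Indeed, for deep $\nu$ the image of $G(O)\cap t^{-\nu}G(O)t^\nu$ in $G_n$ is $B_n$.
So $\CG$ defines a $G(O)$-equivariant perverse sheaf on $G(O)t^\nu G(O)/H$, and we take $F$ to be its middle extension.

\begin{cor} \label{c:exact}
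The functor $\Phi:D_H\to D(\CY_H)$ is t-exact and conservative. For $V\in\Rep(\cG)$, the functor $V\star-$ on $D_H$ is t-exact.
\end{cor}

\begin{proof}
By Proposition \ref{p:strata}, $\Phi$ is t-exact and does not annihilate irreducible objects. For $F\in\CA_H$, the object $\Phi(V\star F)=(\IC_0\star V)\star F$ is perverse by
Propositions \ref{p:split} and \ref{p:strata}(a). Hence so is $V\star F$.
\end{proof}

\section{Comparison of extension groups} \label{s:Ext}

For $F,F'\in\CA_H$, applying $\Phi$ and composing with $\epsilon\star F'$ gives a map
\begin{equation} \label{e:c}
c^i:\Hom(F,\CR\star F'[i])\to\Hom(\Phi(F),\Phi(F')[i]).
\end{equation}
Here the left-hand side means the colimit over finite-dimensional subrepresentations of $\CR$. The goal of this section is to prove:

\smallskip

\emph{the map $c^i$ is bijective for $i=0,1$.}

\smallskip

\noindent This is Theorem \ref{t:Ext}. Most of the work concerns $i=2$ and $H=G(O)$.

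\ssec{Approximation by Weyl modules}

\sssec{}

Fix $\mu\leq\lambda$. Choose a deep $\gamma'$ and a point $z'\in\oCZ^{\gamma'}$ with $\fp(z')$ disjoint from $x$. Near $x$, the $G$-bundle of $z'$ is induced from $\CO(-\lambda\cdot x)$,
so it is trivialized on the punctured disc. Regluing at $x$ defines a map
$$\pi:\Gr\to\CY,\qquad\pi(S^\zeta)\subset\CY^\zeta.$$
By base change, $\pi^*$ commutes with right convolution by $\Sph$. We will only use restrictions of such pullbacks to subschemes of finite type.

For $\mu\leq\zeta\leq\lambda$, set $\fF^\zeta:=\ol S{}^\lambda\cap S^{-,\zeta}$. By (Z1) and (Z3), the restriction of $\pi$ to $\fF^\zeta$ is the composite
$$\fF^\zeta\times\{z'\}\to\CZ^{\lambda-\zeta+\gamma'}\overset{\fq}\to\CY^{\leq\lambda},$$
and here $\fq$ is smooth by (Z4). Hence
\begin{equation} \label{e:pi Z}
\pi^*\IC_\lambda[-d_\lambda]|_{\fF^\zeta}\simeq\IC_{\CZ^{\lambda-\zeta}}[-|\lambda-\zeta|]|_{\fF^\zeta}.
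\end{equation}

\sssec{} \label{sss:u}

Let $\nu$ be deep. Restriction to the point $t^{-\nu}$ gives a map $\pi^*\IC_{-\nu}[-d_{-\nu}]\to\delta_{t^{-\nu}}$. Convolving with $U\in\Sph$, we obtain a natural map
$$u_U:\pi^*(\IC_{-\nu}\star U)[-d_{-\nu}]\to t^{-\nu}\cdot U.$$
If $U$ is supported on $\ol\Gr{}^{\zeta+\nu}$, then $u_U$ is an isomorphism at $t^\zeta$. Indeed, by Sect. \ref{sss:MV}(a), the fiber of the convolution over $t^\zeta$ meets the support in the single point $t^{-\nu}$.

By Theorem \ref{t:Hecke}, the highest weight lines define maps
$$\iota:\IC_\lambda\to\IC_{-\nu}\star\Delta^{\lambda+\nu},\qquad\varpi:\IC_{-\nu}\star\nabla^{\mu+\nu}\to\IC_\mu.$$
They are unique up to scalars, and they are isomorphisms over $\CY^\lambda$ and $\CY^\mu$, respectively. Composing $\pi^*(\iota)$ with $u$, we obtain
$$\phi:\pi^*\IC_\lambda[-d_\lambda]\to t^{-\nu}\cdot\Delta^{\lambda+\nu}[-|\lambda+\nu|].$$

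\begin{prop} \label{p:stalks}
For deep $\nu$, the map $\phi$ is an isomorphism on the stalk at $t^\zeta$ for all $\mu\leq\zeta\leq\lambda$.
\end{prop}

\begin{proof}
Let $A^\zeta$ be the orbit of $t^\zeta$ under $t^{-\nu}N(O)t^\nu$. It is an affine space contained in $S^\zeta\cap t^{-\nu}\Gr^{\zeta+\nu}$.
These orbits exhaust $S^\zeta$ as $\nu$ grows. So we may assume that
$$S^{\zeta'}\cap S^{-,\zeta}\subset A^{\zeta'}\quad\text{for all }\mu\leq\zeta\leq\zeta'\leq\lambda.$$

Let $C$ be the cone of $\phi$. The source and the target of $\phi$ have lisse cohomology on $A^\zeta$, the source by Proposition \ref{p:gap}(b).
Hence $C$ vanishes on $A^\zeta$ as soon as it vanishes at $t^\zeta$.

We argue by descending induction on $\zeta$. The case $\zeta=\lambda$ follows from Sect. \ref{sss:u}. Let $\zeta<\lambda$. By induction, $C|_{\fF^\zeta}$ is supported at $t^\zeta$.
So it suffices to show that $\phi$ induces an isomorphism on $H^\bullet_c(\fF^\zeta,-)$.

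Set $m=|\lambda-\zeta|$. Both cohomologies vanish in degrees $<m$. For the source, this is \eqref{e:pi Z} together with Proposition \ref{p:fiber}.
For the target, which is supported on $\ol S{}^\lambda$, this is Sect. \ref{sss:MV}(b).

On $S^{\zeta'}\cap S^{-,\zeta}$ with $\zeta'<\lambda$, both complexes lie in ordinary degrees $\leq|\lambda-\zeta'|-2$, by Proposition \ref{p:gap}(b) and Sect. \ref{sss:Weyl gap}.
This subscheme has dimension $\frac12|\zeta'-\zeta|$, so it contributes in degrees $\leq m-2$. Therefore, in degrees $\geq m$, both cohomologies are computed
on the open part $S^\lambda\cap S^{-,\zeta}$. There $\phi$ is an isomorphism.
\end{proof}

\ssec{The key injectivity}

\begin{prop} \label{p:key}
Let $\lambda,\mu\in\Lambda$ be arbitrary. For deep $\nu$, the map
$$\theta:\Hom_{\Sph}(\Delta^{\lambda+\nu},\nabla^{\mu+\nu}[2])\to\Hom(\IC_\lambda,\IC_\mu[2]),\qquad e\mapsto\varpi\circ(\IC_{-\nu}\star e)\circ\iota,$$
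is injective.
\end{prop}

\begin{proof}
By Sect. \ref{sss:Weyl gap}, an orbit strictly smaller than both $\Gr^{\lambda+\nu}$ and $\Gr^{\mu+\nu}$ contributes to
$\on{RHom}(\Delta^{\lambda+\nu},\nabla^{\mu+\nu})$ in degrees $\geq4$. There are four cases.

\smallskip

\noindent(i) If $\lambda$ and $\mu$ are incomparable, no other orbits contribute, and the source of $\theta$ is zero.

\smallskip

\noindent(ii) Let $\mu<\lambda$. Then $e$ is determined by its restriction to $\Gr^{\mu+\nu}$. There $\Delta^{\lambda+\nu}$ lies in perverse degrees $\leq-2$, so this restriction is determined
by the induced map of constant local systems $\pH^{-2}$. Thus, if $e\neq0$, then $e$ is non-zero on the stalk at $t^{\mu+\nu}$.

By the naturality of $u$ we have, up to shifts,
$$u_{\nabla^{\mu+\nu}}\circ\pi^*((\IC_{-\nu}\star e)\circ\iota)=(t^{-\nu}\cdot e)\circ\phi.$$
By Proposition \ref{p:stalks}, the right-hand side is non-zero at $t^\mu$. Since $\pi^*(\varpi)$ is an isomorphism at $t^\mu$, we get $\theta(e)\neq0$.

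\smallskip

\noindent(iii) The case $\mu>\lambda$ follows from (ii) by Verdier duality. Duality exchanges $\Delta$ with $\nabla$ and, up to non-zero scalars, $\iota$ with $\varpi$.

\smallskip

\noindent(iv) Let $\mu=\lambda$. Then $e$ is determined by its class in $H^2_{G(O)}(\Gr^{\lambda+\nu})$. As $\lambda+\nu$ is regular, restriction to $t^{\lambda+\nu}$ identifies this group with $H^2(\on{pt}/T)$.
Pull back $\theta(e)$ along the map $\on{pt}/T\to\CY^\lambda$ given by the $T$-bundle $\CO(-\lambda\cdot x)$. The fiber of the convolution is a single $T$-fixed point,
so we recover the class of $e$.
\end{proof}

\ssec{Extensions at the spherical level}

\sssec{}

For $U\in\Sph$, set
$$\mathsf L^i(U):=\Hom(U,\CR[i]),\qquad\mathsf G^i(U):=\Hom(\IC_0\star U,\IC_0[i]).$$
As in \eqref{e:c}, we have a morphism of cohomological functors $c^i:\mathsf L^i\to\mathsf G^i$.

\begin{prop} \label{p:sph}
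Let $V\in\Rep(\cG)$. The map $\mathsf L^0(V)\to\mathsf G^0(V)$ is bijective, $\mathsf L^1(V)=\mathsf G^1(V)=0$, and the map $\mathsf L^2(V)\to\mathsf G^2(V)$ is injective.
\end{prop}

\begin{proof}
By Theorem \ref{t:Hecke}, the map $c^0$ is the Frobenius reciprocity isomorphism. Since $\cG/\cT$ is affine, $\mathsf L^1(V)=\Ext^1_\cG(V,\CR)=\Ext^1_\cT(V,\sfe)=0$.
The vanishing of $\mathsf G^1(V)$ is Corollary \ref{c:Ext1}.

\smallskip

For $i=2$, move $V$ to the other side by duality. We have $\CR\otimes V^*\simeq\on{Ind}^\cG_\cT(V^*)$, compatibly with evaluation at the base point. So $c^2$ is a direct sum of maps
$$c_\lambda:\Hom(\delta_1,\CR_\lambda[2])\to\Hom(\IC_0,\IC_\lambda[2]),$$
where $c_\lambda$ is defined by the evaluation $\CR_\lambda\to\sfe^\lambda$.

The variety $\cG/\cT$ is the open orbit in $\cG/\cB\times\cG/\cB^-$. For regular dominant $\nu_0$, it is the non-vanishing locus of the invariant section in
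$(\Delta^{\nu_0})^*\otimes\nabla^{\nu_0}$. Therefore
$$\CR_\lambda\simeq\underset{\nu}{\on{colim}}\,(\Delta^\nu)^*\otimes\nabla^{\lambda+\nu},$$
where $\nu$ runs over the large multiples of $\nu_0$. On each term, the evaluation is the tensor product of the projections $(\Delta^\nu)^*\to\sfe^{-\nu}$ and $\nabla^{\lambda+\nu}\to\sfe^{\lambda+\nu}$.

Thus any $\xi\in\Hom(\delta_1,\CR_\lambda[2])$ is represented, for $\nu$ as deep as we wish, by a composite
$$\delta_1\to(\Delta^\nu)^*\star\Delta^\nu\overset{\on{id}\star e}\longrightarrow(\Delta^\nu)^*\star\nabla^{\lambda+\nu}[2],\qquad e:\Delta^\nu\to\nabla^{\lambda+\nu}[2].$$
The projection $\IC_0\star(\Delta^\nu)^*\to\IC_{-\nu}$ commutes with $e$, since they act on different factors of the convolution. Hence, by Theorem \ref{t:Hecke}, $c_\lambda(\xi)$ is the composite
$$\IC_0\overset{\iota}\to\IC_{-\nu}\star\Delta^\nu\overset{e}\to\IC_{-\nu}\star\nabla^{\lambda+\nu}[2]\overset{\varpi}\to\IC_\lambda[2].$$
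If it vanishes, then $e=0$ by Proposition \ref{p:key}, and so $\xi=0$.
\end{proof}

\begin{cor} \label{c:conn}
If $U\in\Sph$ lies in perverse degrees $\leq0$, then $\mathsf L^i(U)\to\mathsf G^i(U)$ is bijective for $i=0,1$.
\end{cor}

\begin{proof}
The truncation triangle and the vanishing of $\mathsf L^1(\pH^0U)$ give
$$\mathsf L^0(U)=\mathsf L^0(\pH^0U),\qquad\mathsf L^1(U)=\ker\left(\mathsf L^0(\pH^{-1}U)\to\mathsf L^2(\pH^0U)\right).$$
Since $\Phi$ is t-exact, the same formulas hold for $\mathsf G$. Now apply Proposition \ref{p:sph}.
\end{proof}

\ssec{Passage to an arbitrary level}

\sssec{}

Let $F'\in\CA_H$. The functor $-\star F':D(\CY)\to D(\CY_H)$ has the left adjoint
$$E\mapsto E\star F'^\vee:=p_!(q^*E\otimes r^*\BD F').$$
Indeed, $q$ is proper on the support of $r^*F'$, and the K\"unneth formula along the fibration $p$ gives
$\mathcal Hom(r^*\BD F',p^!E')\simeq p^*E'\otimes r^*F'$.

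The same formula defines the left adjoint $D_H\to\Sph$ of $-\star F':\Sph\to D_H$. In both cases, the unit and the counit are obtained by convolution from the same maps of kernels,
namely those induced by the Verdier pairing of $F'$ with $\BD F'$. Thus the two adjunctions are compatible with the associativity isomorphism
$(\IC_0\star F)\star F'^\vee\simeq\IC_0\star(F\star F'^\vee)$.

\begin{thm} \label{t:Ext}
For $F,F'\in\CA_H$, the map \eqref{e:c} is bijective for $i=0,1$. Moreover, the functor $V\mapsto\Hom(F,V\star F')$ is corepresented by an object of $\Rep(\cG)$.
\end{thm}

\begin{proof}
Set $U:=F\star F'^\vee\in\Sph$. For $V\in\Rep(\cG)$ we have
$$\Hom(U,V[i])=\Hom(F,V\star F'[i]),$$
and this vanishes for $i<0$ by Corollary \ref{c:exact}. So $U$ lies in perverse degrees $\leq0$, and $\pH^0U$ corepresents the functor in question.
By adjunction, \eqref{e:c} is the map $\mathsf L^i(U)\to\mathsf G^i(U)$. It remains to apply Corollary \ref{c:conn}.
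\end{proof}

\section{Semi-simplicity} \label{s:ss}

In this section we prove Theorem \ref{t:main}(a). Throughout, $F\in\CA_H$ is irreducible, and $\nu$ and $\CG_F$ are as in Sect. \ref{sss:leading}.

\ssec{Digression: translates of $B(O)$-equivariant sheaves}

\begin{lem} \label{l:transl}
Let $\CG$ be a perverse sheaf on $G(O)/H$, and let $g\in G(O)$. If both $\CG$ and $g^*\CG$ are $B(O)$-equivariant, then $g^*\CG\simeq\CG$.
\end{lem}

\begin{proof}
We work in $G_n$. Let $\Sigma$ be the subgroup generated by $B_n$ and $gB_ng^{-1}$. It is closed and connected, and its $k$-points preserve the isomorphism class of $\CG$.
So it suffices to show that $g\in\Sigma$.

Both $T$ and $gTg^{-1}$ are maximal tori of $\Sigma$. Multiplying $g$ on the left by an element of $\Sigma$, we may assume that $g$ normalizes $T$; we still have $gB_ng^{-1}\subset\Sigma$.
The centralizer of $T$ in $G_n$ is $T_n\subset B_n$. So we may further assume that $g$ lies in the constant subgroup $G\subset G_n$.

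The Borel subgroups $B$ and $gBg^{-1}$ generate a parabolic subgroup of $G$ contained in $\Sigma$, and they are conjugate inside it. Since $B$ is its own normalizer, this parabolic subgroup contains $g$.
\end{proof}

\ssec{Irreducible quotients}

\begin{prop} \label{p:CT}
For any $\eta$, every irreducible quotient $\CG$ of $\CT_\eta(F)$ is isomorphic to $\CG_F$.
\end{prop}

\begin{proof}
Stratify $S^{-\eta}\cap\ol\Gr{}^{-w_0\nu}$ by smooth connected subvarieties $Z$ with the following property: there are a dominant $\nu'$ and a morphism $g:Z\to G(O)$ such that
$s^{-1}\in G(O)t^{\nu'}g(s)$ for $s\in Z$. This is possible because the orbit maps of $G(O)$ on $\Gr$ have Zariski-local sections.

Let $F_Z$ be the pullback of $F_{\nu'}$ along $(s,u)\mapsto g(s)u$. The contribution of $Z$ to $\on{pr}_!a^*F[-|\eta|]$ is
$$C_Z=\on{pr}_!F_Z[\,|\nu'-\eta|\,],\qquad\text{where }|\nu'-\eta|\geq2\dim Z.$$
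An automorphism of $Z\times G(O)/H$ turns $F_Z$ into $\sfe_Z\boxtimes F_{\nu'}$, and $\on{pr}_!$ raises perverse degrees by at most $\dim Z$. Hence $C_Z$ lies in perverse degrees $\leq0$.
Moreover, $\pH^0C_Z=0$ unless $\nu'=\nu$ and $|\nu-\eta|=2\dim Z$.

It follows that $\CT_\eta(F)$ has a filtration whose graded pieces are quotients of the $\pH^0C_Z$. So there is a non-zero map $C_Z\to\CG$ for some $Z$ that satisfies the last two conditions.
By adjunction, we obtain a non-zero map
$$F_Z[\dim Z]\to\on{pr}^*\CG[\dim Z].$$
Both sides are irreducible perverse sheaves, so this map is an isomorphism. Restricting to a point $s\in Z$, we get $g(s)^*\CG_F\simeq\CG$.
Since $\CG$ is $B(O)$-equivariant, Lemma \ref{l:transl} applies.
\end{proof}

\begin{cor} \label{c:quot} \hfill

\smallskip

\noindent{\em(a)} Every non-zero quotient of $\IC_\lambda\star F$ surjects onto $\IC_\mu(\CG_F)$ for some $\mu$.

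\smallskip

\noindent{\em(b)} There exist $\eta',\eta''\in\Lambda$ such that for every $\mu$ there are maps
$$\IC_{\mu-\eta'}\star F\twoheadrightarrow\IC_\mu(\CG_F)\hookrightarrow\IC_{\mu-\eta''}\star F.$$
\end{cor}

\begin{proof}
Let $Q\neq0$ be a quotient of $\IC_\lambda\star F$. For each stratum $i$, the functor $\pH^0i^*$ is right exact. By Proposition \ref{p:strata}, $\pH^0i^*Q$ therefore vanishes for all strata except
finitely many of the form $\CY_H^\mu$. It does not vanish for all strata, since some stratum meets the support of $Q$ in a non-empty open subset.

Choose a minimal $\mu$ with $\pH^0\mathbf i_\mu^*Q\neq0$. By Propositions \ref{p:strata}(c) and \ref{p:CT}, this sheaf surjects onto $\ev^*\CG_F[d_\mu]$. Let $Q'$ be the image of the resulting non-zero map
$$Q\to\pH^0(\mathbf i_\mu)_*(\ev^*\CG_F[d_\mu]).$$
Then $Q'$ contains $\IC_\mu(\CG_F)$. The quotient $Q'/\IC_\mu(\CG_F)$ is a quotient of $Q$ supported on the boundary of $\CY_H^\mu$.
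By the minimality of $\mu$, its $\pH^0i^*$ vanishes for all strata, so it is zero. This proves (a).

If $Q=\IC_\lambda\star F$, we can take $\mu=\lambda+\eta'$, where $\eta'$ is minimal with $\CT_{\eta'}(F)\neq0$. This $\eta'$ does not depend on $\lambda$, which gives the surjection in (b).
The embedding is obtained by applying this to $\BD F$ and dualizing.
\end{proof}

\ssec{Endomorphism algebras}

\begin{prop} \label{p:End}
For any $V\in\Rep(\cG)$, the algebra $\End(\Phi(V\star F))$ is finite-dimensional and semi-simple.
\end{prop}

\begin{proof}
Let $A=\Hom(F,\CO(\cG)\star F)$ be the endomorphism algebra of the free $\CO(\cG)$-module on $F$. The second action of $\cG$ on $\CO(\cG)$ gives an action on $A$ by algebra automorphisms.
As a representation, $A$ is dual to the corepresenting object of Theorem \ref{t:Ext}. In particular, $A$ is finite-dimensional, and
$$\Hom_\cG(W,A)=\Hom(F,W^*\star F),\qquad W\in\Rep(\cG).$$

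Suppose that the radical of $A$ is non-zero, and let $J$ be its last non-zero power. Then $J$ is $\cG$-stable and $J^2=0$. The embedding $J\subset A$ corresponds to a non-zero map $f:F\to J^*\star F$.
The multiplication $J\otimes J\to A$ corresponds to the composite
$$F\overset{f}\longrightarrow J^*\star F\overset{\on{id}\star f}\longrightarrow J^*\star J^*\star F.$$
The first arrow is injective because $F$ is irreducible, and then the second is injective by Corollary \ref{c:exact}. This contradicts $J^2=0$. So $A$ is semi-simple.

\smallskip

The $\CO(\cG)$-module $\CO(\cG)\otimes V$ in $\Ind(\Rep(\cG))$ is a direct sum of $\dim V$ copies of $\CO(\cG)$. So the endomorphism algebra $A_V$ of the module $\CO(\cG)\star V\star F$ is a matrix algebra over $A$.
By Theorem \ref{t:Ext},
$$\End(\Phi(V\star F))\simeq\Hom(V\star F,\CR\star V\star F)=(A_V)^\cT,$$
and this is an isomorphism of algebras because $\epsilon$ is an action. The torus $\cT$ acts on each simple factor of $A_V$ through a torus of inner automorphisms.
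Hence the invariants form a product of matrix algebras.
\end{proof}

\ssec{Conclusion}

\sssec{}

The following statement contains Theorem \ref{t:main}(a).

\begin{thm} \label{t:ss}
For every $\lambda$, the perverse sheaf $\IC_\lambda\star F$ is a finite direct sum of objects $\IC_\mu(\CG_F)$. Each $\IC_\mu(\CG_F)$ is a direct summand of $\Phi(V\star F)$ for some $V\in\Rep(\cG)$.
\end{thm}

\begin{proof}
By Proposition \ref{p:split}, any finite direct sum of objects $\IC_\lambda\star F$ is a direct summand of some $\Phi(V\star F)$. So its endomorphism algebra is semi-simple.
This has two consequences. The image of any map $\IC_{\lambda}\star F\to\IC_{\lambda'}\star F$ is a direct summand. Any non-zero map between
indecomposable direct summands of such objects is an isomorphism.

By the first consequence and Corollary \ref{c:quot}(b), $\IC_\mu(\CG_F)$ is a direct summand of $\IC_{\mu-\eta''}\star F$. This proves the second assertion.

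Since its endomorphism algebra is finite-dimensional, $\IC_\lambda\star F$ is a finite direct sum of indecomposable objects. By Corollary \ref{c:quot}(a), each of them
surjects onto some $\IC_\mu(\CG_F)$. By the second consequence, this surjection is an isomorphism.
\end{proof}

\section{The equivalence and its applications} \label{s:proof}

In this section we combine Theorems \ref{t:Ext} and \ref{t:ss}.

\ssec{Proof of Theorem \ref{t:main}(b)}

\sssec{}

By Theorem \ref{t:ss}, $\Phi$ defines an exact functor $\CA_H\to\CB_H$. By the same theorem and Sect. \ref{sss:leading}, every irreducible object of $\CB_H$ is a direct summand of $\Phi(F')$ for some $F'\in\CA_H$.

Let $\Psi:\Ind(\CB_H)\to\Ind(\CA_H)$ be the right adjoint of the ind-extension of $\Phi$. It commutes with filtered colimits. The action $\epsilon$ gives a map of monads
$$\CR\star-\,\to\,\Psi\circ\Phi,$$
and it is an isomorphism by Theorem \ref{t:Ext} for $i=0$. Thus $\Psi$ lifts to a functor $\Ind(\CB_H)\to\Hecke_H$, whose left adjoint is $\Conv$.
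By the Barr--Beck theorem, it remains to show that $\Psi$ is exact and conservative.

\sssec{}

We claim that for $F\in\CA_H$, $E\in\CB_H$ and $\xi\in\Ext^1(\Phi(F),E)$, there is a surjection $\widetilde F\to F$ in $\CA_H$ such that the pullback of $\xi$ to $\Phi(\widetilde F)$ vanishes.

By induction on the length of $E$ and the long exact sequence, we may assume that $E$ is irreducible. We may then replace $E$ by an object $\Phi(F')$ of which it is a direct summand.
By Theorem \ref{t:Ext} for $i=1$, the class $\xi$ comes from an extension
$$0\to V\star F'\to\widetilde F\to F\to0$$
with $V\subset\CR$ finite-dimensional. This $\widetilde F$ has the required property.

\sssec{}

Let $E_1\to E_2$ be a surjection in $\CB_H$. By the claim, any map $\Phi(F)\to E_2$ lifts to $E_1$ after pullback along some surjection $\widetilde F\to F$. This means that $\Psi(E_1)\to\Psi(E_2)$ is surjective.
Passing to filtered colimits, we see that $\Psi$ is exact.

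Every non-zero object of $\Ind(\CB_H)$ has an irreducible sub-object, which receives a non-zero map from some $\Phi(F')$. So $\Psi$ does not annihilate non-zero objects.
Being exact, it is conservative. Hence $\Conv$ is an equivalence.

\sssec{}

We have $\Conv(\CR\star F)=\Phi(F)\in\CB_H$, so finitely generated modules go to $\CB_H$. Conversely, every module is a filtered union of finitely generated ones.
So a module of finite length is finitely generated.
\qed

\ssec{Applications} \label{ss:appl}

\sssec{}

The first application is immediate from the theorem.

\begin{cor}
The category $\CB_H$ depends only on the formal disc at $x$, and not on $X$. Every finitely generated object of $\Hecke_H$ has finite length.
The irreducible objects of $\Hecke_H$ are in bijection with pairs $(\mu,\CG)$, where $\mu\in\Lambda$ and $\CG$ is an irreducible $B(O)$-equivariant perverse sheaf on $G(O)/H$.
\end{cor}

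Note that this is the classification one would obtain from the decomposition of $\Fls$ into $G(O)$-orbits, if $\Fls$ were a variety.
The middle extension $\IC_0$ corresponds to the free module $\CR$.

\begin{cor}
The Weyl group acts on $\CB_H$ by exact self-equivalences, with $w(\IC_\lambda\star F)\simeq\IC_{w(\lambda)}\star F$ functorially in $F\in\CA_H$.
\end{cor}

\begin{proof}
The Weyl group acts on $\cG/\cT$ by $\cG$-equivariant automorphisms. Hence it acts on the algebra $\CR$ and on $\Hecke_H$, and $w$ sends the module $\CR_\lambda$ to $\CR_{w(\lambda)}$.
The fiber of $\CR_\lambda$ at the base point is $\sfe^\lambda$, so $\Conv(\CR_\lambda\star F)\simeq\IC_\lambda\star F$ by Theorem \ref{t:Hecke}.
\end{proof}

\sssec{}

Finally, let $k$ have positive characteristic, let $\sfe=\ol{\mathbb F}_\ell$, and let $G$ be simple of adjoint type. Let $\bG\supset\bT$ be the groups over $\sfe$ whose Frobenius twists are $\cG\supset\cT$,
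and let $\bG_1$ be the Frobenius kernel. Assume that $\ell$ is larger than the Coxeter number, that $\ell>19$ in type $E_7$, and that $\ell>31$ in type $E_8$.

Let $\Rep_0(\bG)$ and $\Rep_0(\bG_1\bT)$ be the extended principal blocks. They consist of the representations whose irreducible subquotients have highest weights of the form
$w(\rho)-\rho+\ell\mu$, where $w$ is in the Weyl group and $\mu$ is a character of $\bT$.

Under these assumptions, \cite[Theorem 11.2]{BeR} provides an equivalence $\Rep_0(\bG)\simeq\CA_{I^0}$. It intertwines the action of $\Rep(\cG)$ by tensor product with
Frobenius pullbacks and its action by convolution.

\begin{thm}
There is an equivalence of abelian categories
$$\Rep_0(\bG_1\bT)\simeq\CB_{I^0},$$
under which the restriction functor $\Rep_0(\bG)\to\Rep_0(\bG_1\bT)$ corresponds to convolution with $\IC_0$.
\end{thm}

\begin{proof}
The quotient $\bG/\bG_1\bT=\cG/\cT$ is affine. So induction identifies $\bG_1\bT$-modules with $\CR$-modules in $\Ind(\Rep(\bG))$, and restriction corresponds to taking the free module.
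(The algebra $\CR$ is insensitive to the normalization of the Satake equivalence, since all maximal tori of $\cG$ are conjugate.)

By the linkage principle and Steinberg's tensor product theorem (see \cite{Ja}), $\Rep_0(\bG)$ is a direct factor of $\Rep(\bG)$ as a $\Rep(\cG)$-module category.
An irreducible $\bG_1\bT$-module has the form $L(\mu_0)\otimes\sfe^{\ell\mu_1}$ with $\mu_0$ restricted, and its induction is the tensor product of $L(\mu_0)$ with the Frobenius pullback of $\CR_{\mu_1}$.
Hence $\CR$-modules in $\Ind(\Rep_0(\bG))$ correspond to $\Ind(\Rep_0(\bG_1\bT))$.

By \cite{BeR}, the former category is $\Hecke_{I^0}$. Now apply Theorem \ref{t:main}(b) and pass to objects of finite length.
\end{proof}

\end{document}
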